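\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{\bf Classification of the line-soliton solutions of KPII\\ without the Wronskian ansatz}
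\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chakravarty and Kodama classified the line-soliton solutions of the Kadomtsev--Petviashvili II (KPII) equation by derangements. Their classification, like its extensions by Kodama and Williams, assumes that the solution is given by a Wronskian of real exponentials. In this paper that assumption is removed. We consider real bounded solutions which, on a half-line in time, approach arbitrary profiles exponentially along finitely many rays and decay exponentially elsewhere. We prove that each of them is the Wronskian solution of a unique irreducible totally non-negative matrix. No smallness or genericity is required. It follows that a list of amplitudes and directions occurs at infinity for such a solution if and only if its wave numbers form a derangement.
\end{abstract}

\tableofcontents

\section{The KPII equation and its line-soliton solutions}

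The KPII equation \cite{KP},
\begin{equation}\label{KP}
(-4u_t+u_{xxx}+6uu_x)_x+3u_{yy}=0,
\end{equation}
is an integrable model of weakly two-dimensional long waves. Its best known solutions are built from the phases $\theta(k)=kx+k^2y+k^3t$. Take real numbers $k_1<\dots<k_M$ and a real $N\times M$ matrix $A=(a_{nm})$ of rank $N$, with $0<N<M$. Put $f_n=\sum_m a_{nm}e^{\theta(k_m)}$ and
\begin{equation}\label{tau}
u_A=2\partial_x^2\log\tau_A,\qquad
\tau_A=\Wr(f_1,\dots,f_N)=\sum_{|I|=N}A(I)\,V(I)\,e^{\theta_I}.
\end{equation}
Here $A(I)$ is the minor on the columns $I$, $V(I)=\prod_{i<j;\,i,j\in I}(k_j-k_i)$, and $\theta_I=\sum_{i\in I}\theta(k_i)$. Phase constants are absorbed in $A$, which we take in reduced row-echelon form (RREF). The matrix is \emph{totally non-negative} (TNN) if all $A(I)\ge0$. It is \emph{irreducible} if it has no zero column and no row consisting of the pivot alone. The case $N=1$, $M=2$ gives the one-soliton
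\[
u=\tfrac12a^2\sech^2\tfrac12\big(\theta(k_2)-\theta(k_1)+\text{const}\big),
\]
with \emph{amplitude} $a=k_2-k_1$ and \emph{direction} $c=k_1+k_2$.

Following \cite{K04,BC}, Chakravarty and Kodama \cite{CK} described $u_A$ for irreducible TNN matrices and generic $k_m$. There are $N$ solitons as $y\to\infty$ and $M-N$ solitons as $y\to-\infty$, and their index pairs form a derangement, that is, a permutation of $\{1,\dots,M\}$ without fixed points.

\paragraph{General line-soliton solutions.}
In \cite{CK}, line-soliton solutions are introduced by a qualitative property: they are real, non-singular, and exponentially small away from certain rays. The classification, however, concerns only the family \eqref{tau}. To ask whether there are other such solutions, we first make the qualitative property precise.

Given $\varepsilon,\beta>0$, call a smooth function $f(x,y,t)$, $t\le0$, \emph{localized} in a region if, for every multi-index $\alpha$,
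\[
|\partial^\alpha f|\le C_\alpha\,e^{-\varepsilon(|x|+|y|)+\beta|t|}\qquad\text{in that region}.
\]

\begin{definition}\label{def}
A real smooth solution $u$ of \eqref{KP} on $\R^2\times(-\infty,0]$ is a \emph{line-soliton solution} if the following hold for some $\varepsilon,\beta>0$.
\begin{enumerate}
\item[(i)] There are finite sets $\cC^\pm\subset\R$ and smooth \emph{profiles} $U_c^\pm(\zeta,t)$ with $|\partial^\alpha U_c^\pm|\le C_\alpha e^{-\varepsilon|\zeta|+\beta|t|}$, such that
\[
u-\sum_{c\in\cC^\pm}U^\pm_c(x+cy,t)\quad\text{is localized in }\pm y\ge0.
\]
\item[(ii)] The function $u$, each of its derivatives, and $v:=\int_{-\infty}^xu_y\,dx'$ are bounded.
\end{enumerate}
\end{definition}

The profiles are arbitrary and need not be traveling waves. The factor $e^{\beta|t|}$ allows an interaction region whose diameter grows linearly in time, and inside that region only boundedness is assumed.

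\begin{theorem}\label{main}
A nonzero function $u$ is a line-soliton solution if and only if $u=u_A$ for some real $k_1<\dots<k_M$ and some irreducible TNN matrix $A$ in RREF. The numbers $k_m$ and the matrix $A$ are uniquely determined by $u$.
\end{theorem}

The same holds for solutions on $t\ge0$. Indeed the inversion $(x,y,t)\to(-x,-y,-t)$ preserves \eqref{KP}, and it preserves the family of TNN solutions \cite[Section 4]{CK}.

Each nonzero profile turns out to be a multi-soliton of the Korteweg--de Vries (KdV) equation (Lemma~\ref{profile}). Hence a line-soliton solution has two lists $S^\pm$ of pairs $(a,c)$, the amplitudes and directions of its asymptotic line-solitons as $y\to\pm\infty$. To each pair in $S^+$ attach an arrow from $\frac12(c-a)$ to $\frac12(c+a)$. To each pair in $S^-$ attach an arrow from $\frac12(c+a)$ to $\frac12(c-a)$.

\begin{theorem}\label{class}
Let $S^\pm$ be finite lists of pairs $(a,c)$ with $a>0$, not both empty. They belong to some line-soliton solution if and only if every endpoint of an arrow is the tail of exactly one arrow and the head of exactly one arrow. In that case the arrows define a derangement $\pi$ of the endpoints, and the line-soliton solutions with these lists are in bijection with the TNN Grassmann cell labeled by $\pi$.
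\end{theorem}

The closest earlier results are those of Kodama and Williams. They identified the derangement of \cite{CK} with Postnikov's label of the cell containing $A$ \cite{Pos,KW14}. They also proved that a solution of the form \eqref{tau} is regular for all times only if $A$ is TNN \cite{KW13}. These results take the form \eqref{tau} as given. Alegr\'ia et al.\ \cite{ACMPT} characterized one-solitons, resonant solitons with $N=1$, and 2-solitons by differential conditions imposed on the $\tau$-function. Stability theory \cite{Miz15,Miz26} and scattering theory \cite{BPP12,Wu} study perturbations of a solution which is already known to be of the form \eqref{tau}. For KdV-type equations, rigidity theorems in the spirit of Theorem~\ref{main} are due to Martel and Merle \cite{MM} and to Friederich \cite{Fr}. We know of no earlier derivation of \eqref{tau} from the shape of a KPII solution.

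The proof studies Sato's formal wave function \cite{Sato}. In Section~\ref{s2} we show that, after multiplication by a polynomial, its negative part is localized and converges for large $k$. In Section~\ref{s3} we continue it meromorphically to all $k$ and conclude that it is rational. This gives a Wronskian formula whose exponents might be complex or repeated. In Section~\ref{s4} we exclude such exponents and prove total non-negativity. Section~\ref{s5} contains the converse and the proof of Theorem~\ref{class}.

\section{The wave function and asymptotic line-solitons}\label{s2}

Throughout Sections~\ref{s2}--\ref{s4}, $u$ is a line-soliton solution. Put
\[
H_0=\partial_y-\partial_x^2,\qquad H=H_0-u,\qquad
L=\partial_t-\partial_x^3-\tfrac32u\,\partial_x-\tfrac34(u_x+v).
\]
Integrating \eqref{KP} from $x=-\infty$ gives $4u_t=u_{xxx}+6uu_x+3v_y$, which is the Lax equation $[H,L]=0$. For an operator $X$ we write $X_k=e^{-\theta(k)}Xe^{\theta(k)}$. Thus $H_k=H-2k\partial_x$.

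\subsection{The asymptotic profiles}

\begin{lemma}\label{profile}
Each nonzero profile $U_c^\pm(x+cy,t)$ is a KdV multi-soliton. That is, it is a TNN solution \eqref{tau} with parameters $\frac12(c\mp a_l)$, $l=1,\dots,n$, where the $a_l>0$ are distinct and each $I$ with $A(I)\neq0$ contains exactly one parameter from each pair.
\end{lemma}

\begin{proof}
Let $U$ be the profile. It is a limit of translates of $u$ along a ray, so it is bounded and $U(x+cy,t)$ solves \eqref{KP}. Hence $\tilde U(\zeta,t)=U(\zeta-\frac34c^2t,t)$ solves the KdV equation $4\tilde U_t=\tilde U_{\zeta\zeta\zeta}+6\tilde U\tilde U_\zeta$. It satisfies $|\tilde U|\le C\min(1,e^{-\varepsilon|\zeta|+\beta'|t|})$ for some $\beta'$, and therefore $\|\tilde U\|_{L^1}\le C(1+|t|)$.

We use the standard scattering theory of $\partial_\zeta^2+\tilde U$ \cite{DT,GGKM}. Let $e^{i\omega\zeta}m$ be the Jost solution normalized at $+\infty$. For $\im\omega\ge0$ one has $|m|\le\exp(\|\tilde U\|_{L^1}/|\omega|)$. The coefficient of the reflected wave is
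\[
b(\omega,t)=-\frac1{2i\omega}\int e^{2i\omega\zeta}\,\tilde U\,m\,d\zeta .
\]
It is holomorphic for $0<\im\omega<\varepsilon/2$ and continuous up to $\R\setminus\{0\}$. The relation $b(\omega,t)=b(\omega,0)e^{2i\omega^3t}$, known for real $\omega$, therefore holds in this strip.

For $|\omega|\ge1$ in the strip, the integral gives $|b(\omega,t)|\le C_\omega e^{\beta''|t|}$, with $\beta''$ independent of $\omega$. On the other hand $|e^{2i\omega^3t}|=e^{2|t|\im\omega^3}$ for $t\le0$. So $b(\omega,0)=0$ on the nonempty open set where $|\omega|>1$ and $2\im\omega^3>\beta''$, and hence $b\equiv0$. A reflectionless solution of KdV is a multi-soliton \cite{DT,GGKM}. Its Wronskian form, written in the original variables, is the one stated.
\end{proof}

Let $A$ be a TNN matrix with pivot set $I_0$, and let $D_A$ be the monic operator in $\partial_x$ with kernel spanned by $f_1,\dots,f_N$. Its symbol, and the associated wave function, are
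\begin{equation}\label{chiA}
D_A(k)=\sum_I\frac{A(I)V(I)e^{\theta_I}}{\tau_A}\prod_{i\in I}(k-k_i),\qquad
\chi_A=\frac{D_A(k)}{\prod_{i\in I_0}(k-k_i)}.
\end{equation}
By the Darboux--Crum formula \cite{MS}, $\chi_A$ solves $H_k\chi_A=0$ with potential $u_A$. It tends to $1$ as $x\to-\infty$.

Let $\chi_c^\pm$ denote this function for the profile $U_c^\pm$, with $\chi_c^\pm=1$ if the profile is zero. It depends only on $\zeta=x+cy$, $t$ and $k$. As $\zeta\to+\infty$ it tends to
\begin{equation}\label{trans}
\prod_{l=1}^n\frac{k-\frac12(c+a_l)}{k-\frac12(c-a_l)}.
\end{equation}
By \eqref{chiA}, its coefficients in powers of $1/k$ are bounded with all derivatives. After decreasing $\varepsilon$ and increasing $\beta$, they approach their limits as $\zeta\to\pm\infty$ at the rate $e^{-\varepsilon|\zeta|+\beta|t|}$, again with all derivatives.

\subsection{Properties of the formal wave function}

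Define the formal series $\chi=\sum_{n\ge0}w_nk^{-n}$ by $w_0=1$ and
\begin{equation}\label{R1}
2\partial_xw_{n+1}=Hw_n,\qquad w_{n+1}\to0\ \text{ as }x\to-\infty .
\end{equation}
Then $H_k\chi=0$ and $u=-2\partial_xw_1$. For $n\ge1$, the function $w_n$ and its derivatives decay exponentially as $x\to-\infty$, locally uniformly in $(y,t)$.

The formal series $L_k\chi$ is annihilated by $H_k$, and its coefficients vanish at $x=-\infty$. A leading coefficient of this series would be independent of $x$, and hence zero. Thus $L_k\chi=0$. With \eqref{R1} this reads
\begin{equation}\label{R2}
\partial_tw_n=\partial_x^3w_n+\tfrac32(\partial_x^2+\partial_y)w_{n+1}+\tfrac32u\,\partial_xw_n+\tfrac34(u_x+v)w_n .
\end{equation}

We compare $\chi$ with the products $\chi^\pm=\prod_{c\in\cC^\pm}\chi_c^\pm=\sum_n w_n^\pm k^{-n}$. Omitting the superscripts on the factors, we have
\[
H_k\chi^\pm=\Big(\sum_cU_c-u\Big)\chi^\pm-\sum_{c\ne c'}\partial_x\chi_c\,\partial_x\chi_{c'}\prod_{c''\ne c,c'}\chi_{c''}.
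\]
The coefficients of a term in the last sum are $O(e^{-\varepsilon|x+cy|+\beta|t|})$, and also $O(e^{-\varepsilon|x+c'y|+\beta|t|})$. After one more decrease of $\varepsilon$, all coefficients of $H_k\chi^\pm$ are therefore localized in $\pm y\ge0$.

The reflection $u(x,-y,t)$ is also a line-soliton solution. We now fix $\varepsilon\le1$ and $\beta$ so that the statements above hold both for $u$ and for its reflection. It is essential below that these two constants do not depend on $n$.

\begin{proposition}\label{asym}
For every $n$, the difference $w_n-w_n^\pm$ is localized in $\pm y\ge0$.
\end{proposition}

\begin{proof}
The claim is trivial for $n=0$. Assume it for $n$, and put $e=w_{n+1}-w^\pm_{n+1}$. By \eqref{R1} and Definition~\ref{def}(ii), $e_x$ is localized in the half-plane. Let $m(y,t)=\int_\R e_x\,dx$. Then $e$ is localized for $x\le0$, and $e-m$ is localized for $x\ge0$. It remains to show that $m=0$. Note that $m\to0$ as $y\to\pm\infty$, and that $\lim_{x\to+\infty}w_{n+1}$ differs from $m$ by a constant.

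If $n=0$, this limit is $-\frac12\int u\,dx$. Integrating \eqref{KP} over $x\in\R$ gives $m_{yy}=0$, so $m=0$. In particular $v\to0$ as $x\to+\infty$.

If $n\ge1$, let $x\to+\infty$ in \eqref{R2}. By the induction hypothesis $w_n$ tends to a constant and its derivatives tend to zero. Hence $m_y=0$, and again $m=0$.
\end{proof}

The conditions $m=0$ are constraints of the kind studied for decaying data by Ablowitz and Wang \cite{AW}.

Let $P(k)$ be $k^2$ times the product of the denominators of all the $\chi_c^\pm$. The extra factor only ensures that $\deg P\ge2$. Both $P\chi^+$ and $P\chi^-$ are polynomials in $k$. Proposition~\ref{asym} therefore gives
\begin{equation}\label{rem}
P\chi=D(k)+r(k),\qquad r(k)=\sum_{n\ge1}g_nk^{-n},
\end{equation}
where $D(k)$ is a monic polynomial in $k$ and \emph{every $g_n$ is localized in the whole plane}. The $g_n$ satisfy the differential equation in \eqref{R1}, and \eqref{R2}. Regard $D$ as a differential operator by replacing $k$ with $\partial_x$. Then
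\begin{equation}\label{source}
H_kr=\phi,\qquad HD=DH_0-\phi,\qquad\text{where }\phi:=-2\partial_xg_1 .
\end{equation}
We shall also need an operator which goes in the opposite direction.

\begin{proposition}\label{B}
There are a localized function $V$ and a real monic operator $B$ in $\partial_x$, of order $d\ge2$, such that
\begin{equation}\label{inter}
H_0B=BH+V .
\end{equation}
The coefficients of $B$ are bounded with all derivatives. Moreover, there is a finite set $\mathcal Q$ of monic polynomials with real roots, with the following property at $t=0$.

For $c\notin\cC^+\cup\cC^-$, every line $x+cy=x_0$ is a union of a bounded number of intervals. On each interval there is $q\in\mathcal Q$ such that $u$, the coefficients of $B-q(\partial_x)$, and any given derivative of these have $L^1$ norms bounded independently of $x_0$.
\end{proposition}

\begin{proof}
Apply \eqref{source} to $u(x,-y,t)$, and then replace $y$ by $-y$. This gives an operator $D'$ with $H^\dagger D'=D'H_0^\dagger-\phi'$, where $\phi'$ is localized and $\dagger$ denotes the formal adjoint. Take adjoints, and let $B=\pm D'^\dagger$ be monic. This proves \eqref{inter}. The bounds on the coefficients follow from Proposition~\ref{asym}.

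Cut the line at $y=0$ and at its intersections with the lines $x+c'y=0$, $c'\in\cC^+\cup\cC^-$. On each piece, every factor in the reflected product $\chi^\pm$ is close to one of its two limits, namely $1$ or an expression \eqref{trans}. Replacing the factors by these limits turns the symbol of $D'$ into one of finitely many polynomials, all with real roots. By Proposition~\ref{asym}, the errors and $u$ are bounded, with their derivatives, by multiples of $e^{-\varepsilon|y|}+\sum_{c'}e^{-\varepsilon|x+c'y|}$. The integral of this function along the line is bounded uniformly in $x_0$.
\end{proof}

\subsection{Convergence of the remainder}

The next estimate is the main use of the time evolution. It rests on the smoothing effect of exponential weights, which goes back to Kato \cite{Kato} and is also basic in \cite{Miz15}.

\begin{proposition}\label{energy}
Let $(g_n)_{n\ge1}$ be real localized functions satisfying $2\partial_xg_{n+1}=Hg_n$ and \eqref{R2}.
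\begin{enumerate}
\item[(i)] If $0<\rho<\varepsilon$ and $|\sigma|<\varepsilon$, then $\|e^{-\rho x+\sigma y}g_n(\cdot,0)\|_{L^2(\R^2)}\le CR^n$ for some $C$ and $R$.
\item[(ii)] If $g_n$ vanishes at $t=0$, then it vanishes for all $t\le0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $0<|\rho|<\varepsilon$, and put $z_n=e^{-\rho x+\sigma y}g_n$. The operator $\cJ=(\partial_x+\rho)^{-1}$ is bounded on $L^2$. With $z=z_n$, the two relations become
\begin{align}
2z_{n+1}&=\cJ(\partial_y-\sigma)z-(\partial_x+\rho)z-\cJ(uz),\label{z1}\\
4z_t&=(\partial_x+\rho)^3z+3\cJ(\partial_y-\sigma)^2z+3u(\partial_x+\rho)z+3vz-3\cJ(\partial_y-\sigma)(uz).\label{z2}
\end{align}
To obtain \eqref{z2} we eliminated $z_{n+1}$ by means of \eqref{z1}. Plancherel's theorem gives
\[
\langle(\partial_x+\rho)^3z,z\rangle=-3\rho\|z_x\|^2+\rho^3\|z\|^2,\qquad
\langle\cJ z_{yy},z\rangle=-\rho\|\cJ z_y\|^2,
\]
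and $|\langle\cJ(uz)_y,z\rangle|\le\|uz\|\,\|\cJ z_y\|$.

Put $\cE_n=\|z_x\|^2+\|\cJ z_y\|^2$. Pairing \eqref{z2} with $z$, and using the bounds on $u$ and $v$, we find
\[
2\tfrac d{dt}\|z\|^2+3\rho\,\cE_n=O\big((\cE_n^{1/2}+\|z\|)\|z\|\big).
\]
Together with \eqref{z1} this yields
\begin{equation}\label{en}
\sgn(\rho)\,\tfrac d{dt}\|z_n\|^2+|\rho|\,\cE_n\le C\|z_n\|^2,\qquad
\|z_{n+1}\|^2\le C(\cE_n+\|z_n\|^2),
\end{equation}
with $C$ independent of $n$ and $t$.

Take $\rho>0$. The integrals $I_n=\int_{-\infty}^0e^{3\beta t}\|z_n\|^2dt$ are finite, since $g_n$ is localized. Integrating the first inequality against $e^{3\beta t}$ gives
\[
\|z_n(0)\|^2+\rho\int_{-\infty}^0e^{3\beta t}\cE_n\,dt\le(C+3\beta)I_n .
\]
The second inequality now gives $I_{n+1}\le C'I_n$, and (i) follows. For (ii), take $\rho<0$ in \eqref{en} and apply Gronwall's inequality backward in time.
\end{proof}

\section{Rationality of the wave function}\label{s3}

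In this section we prove the following.

\begin{proposition}\label{rational}
There is a real monic polynomial $Q(k)$, independent of $(x,y,t)$, such that $Q\chi$ is a polynomial in $k$.
\end{proposition}

We work at $t=0$ until the last step. Put $\delta=\varepsilon/10$, and let $\cF$ be the Hilbert space of complex functions $h$ with
\[
e^{\delta y}h\in L^2(\R^2),\qquad e^{2\delta y}h\in L^2(\R^2).
\]
We study the equation
\begin{equation}\label{eq}
H_kh=\lambda\phi,\qquad k,\lambda\in\C,
\end{equation}
under one of two assumptions:
\[
\text{(I)}\quad h\in\cF;\qquad\qquad\text{(II)}\quad|\re k|\le1\ \text{ and }\ e^{-\delta x/4}h\in\cF .
\]
Put $\rho=0$ in case (I) and $\rho=\delta/4$ in case (II). By interior parabolic estimates, $h$ is smooth and all its derivatives lie in the same weighted space. They also satisfy the pointwise bounds
\begin{equation}\label{point}
|\partial^\alpha h|\le C_\alpha\, e^{\rho x}\min(e^{-\delta y},e^{-2\delta y}).
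\end{equation}
By Proposition~\ref{energy}(i), there is $R$ such that the series $r(k)$ converges in $e^{\delta x/4}\cF$ for $|k|>R$. It is a solution of type (II), with $\lambda=1$, when $|k|>R$ and $|\re k|\le1$.

\subsection{Reduction to the free heat equation}

The potential $u$ does not decay along the rays, so \eqref{eq} is not a compact perturbation of the free equation. We get around this with the operator $B$. For exact soliton potentials, Green's functions have been obtained from the explicit Jost solutions \cite{BPP12}. Here no exact soliton background is available, but the approximate relation \eqref{inter} is enough.

Put $Y=B_kh$. Then
\begin{equation}\label{free}
(H_0)_kY=S,\qquad S:=Vh+\lambda B_k\phi,
\end{equation}
and \eqref{point} gives $|\partial^\alpha S|\le C_\alpha e^{-9\delta(|x|+|y|)}$. Let $\hat S(\xi,y)=\int e^{-i\xi x}S\,dx$ and $\mu=\mu_k(\xi)=-\xi^2+2ik\xi$. Equation \eqref{free} becomes $\hat Y_y-\mu\hat Y=\hat S$. It has the particular solutions
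\[
\Phi_<=\int_{-\infty}^ye^{\mu(y-y')}\hat S(\xi,y')\,dy',\qquad
\Phi_>=-\int_y^\infty e^{\mu(y-y')}\hat S(\xi,y')\,dy',
\]
defined for $\re\mu<9\delta$ and for $\re\mu>-9\delta$, respectively.

\begin{lemma}\label{glue}
In both cases (I) and (II), and for real $\xi$, we have $\hat Y=\Phi_<$ where $\re\mu<8\delta$, and $\hat Y=\Phi_>$ where $\re\mu>-8\delta$.
\end{lemma}

\begin{proof}
For almost every $\xi$ on the line $\im\xi=-\rho$, both $e^{\delta y}\hat Y$ and $e^{2\delta y}\hat Y$ lie in $L^2(\R_y)$. If $\re\mu<-\delta$, then $e^{\delta y}\Phi_<\in L^2$. If $\re\mu>-2\delta$, then $e^{2\delta y}\Phi_>\in L^2$. No nonzero exponential lies in $L^2(\R)$. So on this line $\hat Y=\Phi_<$ in the first range and $\hat Y=\Phi_>$ in the second.

The difference $\Phi_<-\Phi_>$ equals $e^{\mu y}\mathcal M(\xi)$, where
\[
\mathcal M(\xi)=\int_\R e^{-\mu y'}\hat S(\xi,y')\,dy' .
\]
This function is holomorphic where $|\re\mu|<9\delta$ and $|\im\xi|<9\delta$. We have just shown that it vanishes on those intervals of the line $\im\xi=-\rho$ where $-2\delta<\re\mu<-\delta$.

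Let $\Omega=\{\xi:-\rho\le\im\xi\le0,\ |\re\mu|<8\delta\}$. For $\xi=p-is$ with $0\le s\le\rho$,
\[
\re\mu=-(p+\im k)^2+(\im k)^2+s^2+2s\re k .
\]
In both cases, the maximum over $p$ is at least $-\delta/2$. Hence the level set $\re\mu=-3\delta/2$ consists of two arcs crossing the strip, which are points if $\rho=0$. Every point of $\Omega$ is joined to one of these arcs by a horizontal segment in $\Omega$. By the identity theorem, $\mathcal M=0$ on $\Omega$.

Thus $\Phi_<$ and $\Phi_>$ combine into one holomorphic function on the strip $-\rho\le\im\xi\le0$. It decays rapidly in $\xi$ and equals $\hat Y$ on the lower edge. Shifting the contour in the Fourier inversion formula to the real axis proves the lemma.
\end{proof}

The freedom of choice in Lemma~\ref{glue} lets us recover $Y$, and then $h$, by formulas which are holomorphic in $k$.

\begin{lemma}\label{local}
In case (II), $h\in\cF$. Moreover, every $k_0\in\C$ is the center of a disc $\Delta$ on which there are holomorphic families of compact operators $K_k$ on $\cF$ and of vectors $s_k\in\cF$, such that every solution $h\in\cF$ of \eqref{eq} with $k\in\Delta$ satisfies
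\begin{equation}\label{fred}
h=K_kh+\lambda s_k .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: recovering $Y$ from $S$.} Define an operator $\Lambda_k$ on the Fourier side as follows. For $\pm y\ge0$, use $\Phi_>$ if $\re\mu_{k_0}(\xi)\ge\mp5\delta$, and use $\Phi_<$ otherwise. If $\Delta$ is small, then for $k\in\Delta$ the formulas are used only in the following ranges:
\[
\begin{array}{c|cc}
&\Phi_>&\Phi_<\\ \hline
y\ge0&\re\mu_k\ge-6\delta&\re\mu_k\le-4\delta\\
y\le0&\re\mu_k\ge4\delta&\re\mu_k\le6\delta
\end{array}
\]
By Lemma~\ref{glue}, $Y=\Lambda_kS$. Let $\Gamma_k(\xi;y,y')$ be the integral kernel. In each of the four cases of the table, $e^{3\delta|y|}|\Gamma_k|e^{-8\delta|y'|}\le e^{-\delta|y-y'|}$. Since $\re\mu_k\le-\xi^2/2$ for large $|\xi|$, there is $\nu>0$ with
\begin{equation}\label{kernel}
e^{3\delta|y|}\,|\Gamma_k(\xi;y,y')|\,e^{-8\delta|y'|}\le e^{-\nu(1+\xi^2)|y-y'|}.
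\end{equation}
By Young's inequality, $\Lambda_k$ and $\partial_x\Lambda_k$ are bounded from $e^{-8\delta|y|}L^2$ to $e^{-3\delta|y|}L^2$. They are holomorphic in $k$.

The maps $h\mapsto\Lambda_k(Vh)$ and $h\mapsto\partial_x\Lambda_k(Vh)$ from $\cF$ to $e^{-3\delta|y|}L^2$ are compact. Indeed, $e^{-\delta|y|}h\in L^2$ for $h\in\cF$, and $e^{9\delta|y|}V\in L^2\cap L^\infty$. So by \eqref{kernel} the part with $|\xi|\le\Xi$ is Hilbert--Schmidt, and the remaining part has norm $O(1/\Xi)$.

\emph{Step 2: recovering $h$ from $Y$.} Let $J$ be the column vector with entries $(\partial_x+k)^jh$, $0\le j<d$. Let $\mathbf C$ be the companion matrix of $B$. Define the matrix $\mathbf E$ by division of differential operators,
\[
\partial_x^j(\partial_x^2+u)=Q_jB+\sum_{i<d}\mathbf E_{ji}\,\partial_x^i\qquad(0\le j<d),
\]
where $Q_j$ has order at most one. The equations $B_kh=Y$ and \eqref{eq} express $(\partial_x+k)J-\mathbf CJ$ and $(\partial_y+k^2)J-\mathbf EJ$ through $Y$, $Y_x$ and derivatives of $\lambda\phi$. For any real $c$ we obtain
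\begin{equation}\label{ode}
(\partial_y-c\,\partial_x)J=\big[\mathbf G-(k-\tfrac c2)^2\big]J+F,\qquad
\mathbf G=\mathbf E-c\,\mathbf C+\tfrac{c^2}4 .
\end{equation}
Here $F=F_0Y+F_1Y_x+\lambda F_2$. The vectors $F_i$ are polynomials in $k$, the coefficients of $F_0$ and $F_1$ are bounded, and those of $F_2$ are localized. In particular $F\in e^{-3\delta|y|}L^2$.

Choose $c\notin\cC^+\cup\cC^-$ with $|c/2-\re k_0|<\sqrt\delta/4$, and let $\Delta$ have radius less than $\sqrt\delta/4$. Then $\re(k-c/2)^2\le\delta/4$ on $\Delta$. Equation \eqref{ode} is an ordinary differential equation in $y$ along each line $x+cy=x_0$.

If $u=0$ and $B$ has constant coefficients, then $\mathbf E=\mathbf C^2$. Hence, on each interval of Proposition~\ref{B}, $\mathbf G$ is the sum of a constant matrix $(\mathbf C_q-c/2)^2$ and a matrix with uniformly bounded $L^1$ norm. Here $\mathbf C_q$ is the companion matrix of some $q\in\mathcal Q$. \emph{Since the roots of $q$ are real, the eigenvalues of the constant matrix are non-negative.} Let $\gamma_c\ge0$ be the least of these eigenvalues over all $q\in\mathcal Q$. Gronwall's inequality on each interval shows that the propagator of \eqref{ode} satisfies
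\begin{equation}\label{prop}
\|\Psi_k(y,y')\|\le Ce^{(\delta/2-\gamma_c)(y'-y)}\qquad(y\le y'),
\end{equation}
uniformly in $x_0$ and in $k\in\Delta$.

By \eqref{point}, $J=O(e^{-\delta y})$ as $y\to+\infty$ along each line. To see this in case (II), take $k_0=k$, so that $|c|\le3$ and $|\rho c|<\delta$. Variation of constants therefore gives
\begin{equation}\label{back}
J(y)=-\int_y^\infty\Psi_k(y,y')F(y')\,dy' .
\end{equation}
By \eqref{prop} and Young's inequality, the right-hand side is a bounded operator on $\cF^d$, holomorphic in $k$. Since $e^{-3\delta|y|}L^2\subset\cF$, we conclude that $h\in\cF$ in case (II). Substituting $Y=\Lambda_k(Vh+\lambda B_k\phi)$ in the first component of \eqref{back} gives \eqref{fred}.
\end{proof}

\subsection{Continuation in the spectral parameter}

\begin{lemma}\label{large}
For all large real $k$, the only solution $h\in\cF$ of $H_kh=0$ is $h=0$.
\end{lemma}

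\begin{proof}
Apply the preceding proof with $k_0=k$. For large $k$ we have $\gamma_c\ge5\delta$, and then \eqref{prop} and \eqref{back} give $e^{-3\delta y}h\in L^2$. Since $w_1$ is bounded, the same is true of $z=e^{-w_1/k}h$. This function solves
\[
z_y=z_{xx}+\Big(2k-\frac uk\Big)z_x+\Big(\frac{v-u_x}{2k}+\frac{u^2}{4k^2}\Big)z .
\]
Hence $\frac d{dy}\|z\|^2\le(C/k)\|z\|^2\le\delta\|z\|^2$ for large $k$, where the norm is that of $L^2(\R_x)$. The function $e^{-\delta y}\|z\|^2$ is thus non-increasing. It is also integrable near $y=-\infty$, so it vanishes identically.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rational}]
Let $Z_0$ be the set of $k$ for which $H_kh=0$ has a nonzero solution in $\cF$. Let $Z_1$ be the set of $k$ for which \eqref{eq} has a nonzero solution $(h,\lambda)\in\cF\times\C$.

Fix $k_0$. After shrinking the disc $\Delta$, we can write $K_k$ as a fixed operator of finite rank plus an operator $K_k'$ of norm at most $\frac12$. Let $e_1,\dots,e_m$ be a basis of the range of the finite-rank part. Put
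\[
h_0(k)=(1-K'_k)^{-1}s_k,\qquad h_i(k)=(1-K'_k)^{-1}e_i\quad(1\le i\le m).
\]
By \eqref{fred}, every solution has the form $h=\lambda h_0+\sum_ic_ih_i$, and $h_1,\dots,h_m$ are linearly independent. Conversely, such an $h$ solves \eqref{eq} exactly when
\begin{equation}\label{lin}
\lambda(H_kh_0-\phi)+\sum_{i=1}^m c_iH_kh_i=0 .
\end{equation}
Pairing with all test functions turns \eqref{lin} into a system of linear equations in $(\lambda,c_1,\dots,c_m)$, with coefficients holomorphic in $k$. So each set $Z_j\cap\Delta$ is the common zero set of a family of holomorphic minors. It is either all of $\Delta$ or has no accumulation point in $\Delta$. Since $\C$ is connected, each $Z_j$ is either $\C$ or a closed discrete set.

By Lemma~\ref{large}, $Z_0$ is discrete. By Lemma~\ref{local}, $r(k)\in\cF$ for $|k|>R$ and $|\re k|<1$, so $Z_1=\C$. Thus, for $k\notin Z_0$, there is a unique $\tilde r(k)\in\cF$ with $H_k\tilde r=\phi$. Cramer's rule in \eqref{lin} shows that $\tilde r$ is a meromorphic $\cF$-valued function on $\C$.

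The functions $\tilde r$ and $r$ agree on an open set. As distribution-valued functions they therefore agree for all $|k|>R$. So $\tilde r$ has finitely many poles and, as a distribution, is holomorphic at infinity. Let $P_1=\sum_jp_jk^j$ be a monic polynomial which cancels the poles. By Liouville's theorem $P_1r$ is a polynomial in $k$, that is,
\[
\sum_jp_j\,g_{n+j}=0\qquad(n\ge1)\quad\text{at }t=0 .
\]
The $g_n$ are real, so we may replace each $p_j$ by its real part. The sums on the left form a sequence to which Proposition~\ref{energy}(ii) applies. Hence they vanish for all $t\le0$, and we can take $Q=P_1P$.
\end{proof}

\section{Wronskians and total non-negativity}\label{s4}

\subsection{The Wronskian formula}

Let $\Pi$ be a real monic polynomial, and let $E=\ker\Pi(\partial_x)$ be the corresponding real space of functions of $x$. Let $\cA\subset E$ be a subspace with basis $f_1,\dots,f_N$. Let $\tau_\cA$ be the Wronskian of the functions $e^{y\partial_x^2+t\partial_x^3}f_n$, and let $D_\cA$ be the monic operator of order $N$ which annihilates them. We call $(\Pi,\cA)$ \emph{admissible} if, at $t=0$, $\tau_\cA$ has no zeros and the coefficients of $D_\cA$ are bounded with all their $x$-derivatives.

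\begin{proposition}\label{wr}
There is an admissible pair such that $u=2\partial_x^2\log\tau_\cA$ for all $t\le0$.
\end{proposition}

\begin{proof}
Let $\cD$ be the operator with symbol $Q\chi$. Then
\begin{equation}\label{exact}
H\cD=\cD H_0,\qquad L\cD=\cD(\partial_t-\partial_x^3).
\end{equation}
Apply Proposition~\ref{rational} to the reflected solution and take adjoints, as in Proposition~\ref{B}. This gives a real monic operator $\cD^\sharp$ with $H_0\cD^\sharp=\cD^\sharp H$. So $\cD^\sharp\cD=\sum_jb_j\partial_x^j$ commutes with $H_0$, which means that $2\partial_xb_{j-1}=H_0b_j$.

As $x\to-\infty$, each $b_j$ tends to a constant independent of $(y,t)$. By downward induction on $j$, all the $b_j$ are constant. Thus $\cD^\sharp\cD=\Pi(\partial_x)$ for a real polynomial $\Pi$, and $\ker\cD\subset E$ for every $(y,t)$.

If $f$ is a smooth family of elements of $\ker\cD$, then by \eqref{exact} so are $f_y-f_{xx}$ and $f_t-f_{xxx}$. Hence $\cA=e^{-y\partial_x^2-t\partial_x^3}\ker\cD$ is independent of $(y,t)$, and $\cD=D_\cA$. The Wronskian of a fundamental system has no zeros, and the coefficients of $\cD$ are bounded by Proposition~\ref{asym}. Finally, the second coefficient of $\cD$ equals both $-\partial_x\log\tau_\cA$ and $w_1+\text{const}$. Since $u=-2\partial_xw_1$, the formula follows.
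\end{proof}

\subsection{Positivity}

The polynomial $\Pi$ may have complex or repeated roots, so the regularity theorem of \cite{KW13} does not apply. We give a direct argument, based on Darboux transformations. Their relation to regularity for real, distinct parameters is discussed in \cite{BPP16}.

Let $\cG$ be the identity component of the group of units of the algebra $\R[\partial_x]/(\Pi)$, which acts on $E$. Let $W(\cA)$ be the Wronskian of $f_1,\dots,f_N$ at $x=0$. We compute $W(g\cA)$ with the basis $gf_1,\dots,gf_N$, so that the ratio $W(g\cA)/W(\cA)$ does not depend on the basis. We shall use twice the fact that linearly independent analytic functions have a Wronskian which is not identically zero.

\begin{lemma}\label{pos}
If $(\Pi,\cA)$ is admissible, then $W(g\cA)/W(\cA)>0$ for every $g\in\cG$.
\end{lemma}

\begin{proof}
Let $\cO$ be the affine chart $W\ne0$ in the Grassmannian of $N$-dimensional subspaces of $E$. As coordinates on $\cO$ take the derivatives $f_n^{(j)}(0)$, $N\le j<\deg\Pi$, of the basis normalized by $f_n^{(j)}(0)=\delta_{j,n-1}$ for $j<N$. They are differential polynomials in the coefficients of the annihilating operator. By admissibility, the closure $\cK$ of the orbit $\{e^{x\partial_x+y\partial_x^2}\cA:(x,y)\in\R^2\}$ is a compact subset of $\cO$. It is invariant under the $x$- and $y$-flows.

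Let $R_0$ be the largest modulus of a root of $\Pi$. We claim that for any compact invariant set $\cK\subset\cO$ and any $s>R_0$, the sets $(s-\partial_x)^{\pm1}\cK$ again lie in $\cO$. Consider
\[
\eta_\pm(\cA',s)=\frac{W\big((1-\partial_x/s)^{\pm1}\cA'\big)}{W(\cA')},\qquad \cA'\in\cK,\quad R_0<s\le\infty .
\]
These functions are continuous, and equal $1$ at $s=\infty$. Along an orbit, the functions
\[
\psi_\pm(x,y)=e^{\pm(sx+s^2y)}\,\eta_\pm\big(e^{x\partial_x+y\partial_x^2}\cA',s\big)
\]
satisfy $\pm\psi_y=\psi_{xx}+u'\psi$, where $u'=2\partial_x^2\log\tau_{\cA'}$. This is the Darboux--Crum identity \cite{MS}. Namely, if $\tau_1$ is obtained from a Wronskian $\tau$ by adjoining $e^{\theta(s)}$, then $\tau_1/\tau$ solves the heat equation with the potential of $\tau$, and $\tau/\tau_1$ solves the adjoint equation with the potential of $\tau_1$. One applies this to $\cA'$ and to $(s-\partial_x)^{-1}\cA'$.

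Suppose that $\eta_+$ or $\eta_-$ has a zero, and choose one, $(\cA',s)$, with $s$ maximal. Then the corresponding $\psi_\pm$ is non-negative and vanishes at the origin. By the strong maximum principle it vanishes on the whole line $y=0$. So a basis of $(s-\partial_x)^{\pm1}\cA'$ has an identically vanishing Wronskian, which is impossible. This proves the claim.

The sets $(s-\partial_x)^{\pm1}\cK$ are again compact and invariant, so the claim can be iterated. Hence $W(g\cA)\ne0$ for all $g$ in the group generated by the elements $s-\partial_x$, $s>R_0$. For distinct $s_1,\dots,s_{\deg\Pi}$, the elements $(s_i-\partial_x)^{-1}$ are linearly independent modulo $\Pi$. By the inverse function theorem, the products $\prod_i(s_i-\partial_x)$ therefore fill a set with nonempty interior. The generated group is thus open and contains $\cG$. The sign follows from the connectedness of $\cG$.
\end{proof}

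\begin{proposition}\label{tnn}
Suppose $u\ne0$. Among the admissible pairs representing $u$, choose one with $\deg\Pi$ minimal. Then the roots $k_1<\dots<k_M$ of $\Pi$ are real and simple, and $\cA$ is the row space, in the basis $e^{k_mx}$, of an irreducible TNN matrix.
\end{proposition}

\begin{proof}
Let $k_0$ be a root, and let $q$ be its minimal polynomial over $\R$. The operator $T=\Pi(\partial_x)/(\partial_x-k_0)$ has rank one on the complexification $E_\C$, and its image is spanned by $e^{k_0x}$.

If $T\cA=0$, we could replace $\Pi$ by $\Pi/q$. If $e^{k_0x}\in\cA_\C$, we could replace $(\Pi,\cA)$ by $(\Pi/q,\,q(\partial_x)\cA)$. This changes $\tau_\cA$ by an exponential factor, and it preserves admissibility because $D_\cA=D_{q(\partial_x)\cA}\,q(\partial_x)$. By minimality, therefore,
\begin{equation}\label{irr}
T\cA\ne0\qquad\text{and}\qquad e^{k_0x}\notin\cA_\C .
\end{equation}

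Choose a basis of $\cA_\C$ with $Tf_2=\dots=Tf_N=0$. The operator $1+zT$ multiplies the Wronskian by $1+z\alpha(x)$, where
\[
\alpha(x)=\frac{\Wr(Tf_1,f_2,\dots,f_N)}{\Wr(f_1,f_2,\dots,f_N)} .
\]
The function $\alpha$ is not constant. Otherwise the functions $Tf_1-\alpha f_1,f_2,\dots,f_N$, which are independent by \eqref{irr}, would have zero Wronskian. Now $1+zT$ is invertible for all but at most one value of $z$. After a translation in $x$, we may thus assume that $\alpha(0)\ne0$ and that $1+zT$ is invertible for $z=-1/\alpha(0)$.

If $k_0$ is a real multiple root, then $T^2=0$ and $z$ is real. So $1+zT\in\cG$, while $W((1+zT)\cA)=0$. This contradicts Lemma~\ref{pos}.

If $k_0$ is not real, then $T\bar T=0$. The element $g=(1+zT)(1+\bar z\bar T)=1+zT+\bar z\bar T$ is real. It belongs to $\cG$, since $z$ can be joined to $0$ by a path avoiding the exceptional value. Write $Tf=\ell(f)e^{k_0x}$, and take a real basis of $\cA$. Let $\mathbf W$ be its Wronskian matrix at $x=0$, let $\mathbf l=(\ell(f_n))_n$, and let $\mathbf e=(1,k_0,\dots,k_0^{N-1})^{\mathsf T}$. Then $\alpha(0)=\mathbf l\mathbf W^{-1}\mathbf e$, and the determinant formula for a rank-two perturbation gives
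\[
\frac{W(g\cA)}{W(\cA)}
=\frac{\det(\mathbf W+z\,\mathbf e\mathbf l+\bar z\,\bar{\mathbf e}\bar{\mathbf l})}{\det\mathbf W}
=|1+z\alpha(0)|^2-|z|^2\,|\mathbf l\mathbf W^{-1}\bar{\mathbf e}|^2\le0 .
\]
This again contradicts Lemma~\ref{pos}.

So all the roots are real and simple, and $\cA$ is the row space of a matrix $A$ in RREF. Now
\[
W(g\cA)=\sum_IA(I)V(I)\prod_{i\in I}g(k_i),
\]
where the $g(k_i)$ are arbitrary positive numbers. Any nonzero term can be made dominant by taking $g(k_i)$ large for $i\in I$ and equal to $1$ otherwise. By Lemma~\ref{pos}, all nonzero minors have the same sign, and the pivot minor is $1$. Finally, \eqref{irr} says that $A$ is irreducible.
\end{proof}

Propositions~\ref{wr} and~\ref{tnn} prove the ``only if'' part of Theorem~\ref{main}.

For uniqueness, note that $u$ determines $\chi$ through \eqref{R1}, and that $\chi=\chi_A$ for any representation $u=u_A$. If $A$ is irreducible, no $e^{k_ix}$ lies in its row space, so $D_A(k_i)\not\equiv0$. By \eqref{chiA}, the poles of $\chi$ are then exactly the pivot parameters. Hence $u$ determines $D_A$ and its kernel. Since $A$ has no zero column, the kernel determines $k_1,\dots,k_M$ and $A$.

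\section{Index pairing and derangements}\label{s5}

It remains to examine the solutions $u_A$ at infinity. For generic parameters this is the analysis of dominant phases in \cite{BC,CK}. We repeat it in a form which allows coincidences $k_i+k_j=k_{i'}+k_{j'}$, that is, parallel solitons.

\subsection{Dominant phase combinations}

Call $I$ a \emph{basis} if $A(I)\ne0$. For a direction $(x,y)$, give the index $i$ the weight $k_ix+k_i^2y$. If the weights are distinct, there is a unique basis of maximal total weight. It is found by the greedy rule: list the columns by decreasing weight, and keep each one that is not in the span of the earlier ones. Ties occur only in the directions $\pm(-c,1)$ with $c=k_i+k_j$. There the weights are $\pm[(k_m-c/2)^2-c^2/4]$.

\begin{proposition}\label{conv}
For every TNN matrix $A$ and all $k_1<\dots<k_M$, the function $u_A$ is a line-soliton solution.
\end{proposition}

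\begin{proof}
If $\tau$ is a finite sum of real exponentials with positive coefficients, then all derivatives of $\log\tau$ of positive order are bounded. Since $v=2\partial_x\partial_y\log\tau_A$, Definition~\ref{def}(ii) holds. For the same reason, a ratio $\varrho$ of two such sums satisfies $|\partial^\alpha\varrho|\le C_\alpha\varrho$, and hence
\begin{equation}\label{log}
|\partial^\alpha\log(1+\varrho)|\le C_\alpha\,\varrho .
\end{equation}

Let $\cC^\pm=\{k_i+k_j:i<j\}$. Let $\tau_c^\pm$ be the part of \eqref{tau} coming from the bases of maximal weight in the direction $\pm(-c,1)$. These bases share the value of $\sum_{i\in I}(k_i^2-ck_i)$. So $U_c^\pm=2\partial_x^2\log\tau_c^\pm$ depends only on $\zeta=x+cy$ and $t$. Applying \eqref{log} after factoring out the terms with the extreme exponent in $\zeta$, we see that $U_c^\pm$ has the decay required of a profile.

Cover the half-plane $\pm y\ge0$ by finitely many closed cones, each containing exactly one of the directions $\pm(-c,1)$. The greedy basis is constant on either side of this direction within the cone. By continuity, a basis which is maximal anywhere in the cone is maximal in that direction. By compactness, it follows that $\tau_A=\tau_c^\pm(1+\varrho)$ with $\varrho\le Ce^{-\varepsilon(|x|+|y|)+\beta|t|}$ in the cone, for some $\varepsilon,\beta>0$. By \eqref{log}, $u_A-U_c^\pm$ is localized there. After decreasing $\varepsilon$, so are the other profiles.
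\end{proof}

This completes the proof of Theorem~\ref{main}.

\subsection{Classification by asymptotic line-solitons}

\begin{proof}[Proof of Theorem~\ref{class}]
Let $A$ be irreducible and TNN. Let $I$ and $I'$ be the greedy bases just to the left and just to the right of the ray $x+cy=0$, $\pm y>0$. By \eqref{chiA}, the ratio of the limits of $\chi_A$ in the two adjacent sectors is
\[
\prod_{j\in I'}(k-k_j)\Big/\prod_{i\in I}(k-k_i).
\]
By Proposition~\ref{asym}, this ratio also equals \eqref{trans}. So the asymptotic line-solitons on the ray correspond exactly to the pairs $i<j$ with $k_i+k_j=c$, $i\in I\setminus I'$ and $j\in I'\setminus I$. The soliton $[i,j]$ has amplitude $k_j-k_i$.

On the ray, let $X$ be the set of columns whose weight exceeds the common weight of $i$ and $j$. For $y>0$ it consists of the columns $m<i$ and $m>j$. For $y<0$ it consists of the columns with $i<m<j$. To the left of the ray $i$ precedes $j$, and to the right $j$ precedes $i$. By the greedy rule, $[i,j]$ occurs if and only if
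\begin{equation}\label{rank}
\rank(X|i)=\rank(X|j)=\rank(X|i,j)=\rank X+1 ,
\end{equation}
where the bar indicates that the listed columns are adjoined to $X$.

These are the rank conditions of \cite{BC,CK}, and they do not involve the values of the $k_m$. The same index pairs therefore occur as for generic parameters. By \cite[Section 2]{CK}, there is a derangement $\pi$ of $\{1,\dots,M\}$ such that the pairs for $y\to\infty$ are $[i,\pi(i)]$ with $\pi(i)>i$, and the pairs for $y\to-\infty$ are $[\pi(j),j]$ with $\pi(j)<j$. Together with Theorem~\ref{main}, this proves that the condition on the arrows is necessary. It also shows that the endpoints of the arrows are exactly $k_1,\dots,k_M$.

Conversely, suppose the arrows define a derangement $\pi$ of their endpoints $k_1<\dots<k_M$. By \cite{Pos,KW14}, the irreducible TNN matrices in RREF with pairing $\pi$ form a nonempty cell of the TNN Grassmannian. By Theorem~\ref{main}, the map $A\mapsto u_A$ is a bijection from this cell onto the set of line-soliton solutions with the given lists.
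\end{proof}

\begin{example}
Suppose a line-soliton solution has a single asymptotic soliton at each end. The two arrows must form a transposition, so $M=2$ and $N=1$. Hence the solution is the one-soliton. In particular, the two half-solitons cannot be shifted relative to each other.
\end{example}

\begin{example}
Let $S^+=S^-=\{(a_1,c_1),(a_2,c_2)\}$. If the four numbers $\frac12(c_n\pm a_n)$ are distinct, the solutions are exactly the O-, T- or P-type 2-solitons of \cite{K04,CK}. On the boundaries between these types, where $|c_1-c_2|=a_1+a_2$ or $|c_1-c_2|=|a_1-a_2|$, two of the numbers coincide. The common value is then the tail of two arrows.

It was known that the Wronskian formulas degenerate on these boundaries \cite{Miles,CK}. Theorem~\ref{class} shows that no line-soliton solution of any form has these four asymptotic solitons.
\end{example}

\begin{remark}
Suppose a solution satisfies Definition~\ref{def}(ii) for $t\ge0$ and differs from some TNN solution $u_A$ by a function which is localized for $t\ge0$. By the theorems above it is itself a Wronskian solution, with the same parameters $k_m$ and a matrix in the same cell. So every other perturbation must violate these bounds. The proof uses a half-line in time, in Lemma~\ref{profile} and Proposition~\ref{energy}. It also uses exponential convergence along the rays. We have not determined whether a bounded time interval, or slower convergence, would suffice.
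\end{remark}

\end{document}
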